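\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.75cm]{geometry}

\def\pf{\noindent\emph{Proof: }}
\def\stop{\hfill$\Box$\medskip}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{thm}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
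\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Sign-Changing Solutions of the Yamabe Equation]{Infinitely Many Sign-Changing Solutions of the Yamabe Equation on Locally Conformally Flat Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the equation $\Delta_g u-\frac{n-2}{4(n-1)}R(g)u+|u|^{\frac{4}{n-2}}u=0$ on a closed manifold $(M^n,g)$ with $R(g)>0$. We show that it has infinitely many sign-changing solutions, with unbounded energy, in two cases: (i) $M$ is locally conformally flat and $n\geq 4$; (ii) $M$ is not simply connected and $4\leq n\leq 9$. No symmetry and no nondegeneracy is assumed. On a manifold which is not simply connected the solutions concentrate along a shortest non-contractible geodesic of a Yamabe metric. Together with a theorem of Ammann and Humbert, this gives a sign-changing solution on every closed manifold of positive scalar curvature and dimension $n\geq 11$.
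\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a closed connected Riemannian manifold of dimension $n\geq3$ with scalar curvature $R(g)$, and put $c(n)=\frac{n-2}{4(n-1)}$. For $u>0$, the metric $u^{\frac{4}{n-2}}g$ has scalar curvature $c(n)^{-1}K$ exactly when $\Delta_gu-c(n)R(g)u+Ku^{\frac{n+2}{n-2}}=0$. We take $R(g)>0$ and $K=1$, and we allow $u$ to change sign:
\begin{equation}\label{eq:main}
\Delta_g u-c(n)R(g)u+|u|^{\frac{4}{n-2}}u=0 .
\end{equation}
The solutions are the critical points of the even functional
$$E(u)=\frac12\int_M\big(|\nabla u|^2+c(n)R(g)u^2\big)\,dv_g-\frac{n-2}{2n}\int_M|u|^{\frac{2n}{n-2}}\,dv_g .$$

The solution of the Yamabe problem, completed by Aubin \cite{Au} and Schoen \cite{S1}, provides a positive solution of least energy. One would like to know which non-minimal solutions exist. If the exponent is made subcritical, the symmetric mountain pass theorem gives infinitely many, with unbounded energy. The basic question is whether the same is true of (\ref{eq:main}).

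In many cases the known a priori estimates show that such solutions cannot be positive. Suppose $M$ is not conformally diffeomorphic to $S^n$. Schoen \cite{S2} proved that the positive solutions are uniformly bounded when $M$ is locally conformally flat. Yan \cite{Yan} extended this, for $n\geq4$, to positive functions $K$ satisfying a flatness condition. Khuri, Marques and Schoen \cite{KMS} obtained the bound for all metrics when $n\leq24$, using the positive mass theorem. For $n\geq25$ there are special metrics for which it fails \cite{Br,BM,GL}. Thus on a locally conformally flat manifold, or in low dimensions, the question is one about sign-changing solutions. We answer it for two classes of manifolds.

\subsection{Locally Conformally Flat Manifolds}

On the round sphere the answer has long been known.

\begin{thm}\label{thm:Ding}
{\rm (Ding \cite{Ding}).} On the round $S^n$, $n\geq3$, equation $(\ref{eq:main})$ has a sequence of sign-changing solutions whose energies tend to infinity.
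\end{thm}

\noindent
Ding's proof uses a large group of isometries. Symmetry, or a product structure, is also used in \cite{DMPP,Pe,CF}. For manifolds without symmetry the principal result is the following.

\begin{thm}\label{thm:AH}
{\rm (Ammann--Humbert \cite{AH}).} Let $(M^n,g)$ be closed and connected with $R(g)>0$. If $n\geq11$ and $M$ is not locally conformally flat, then $(\ref{eq:main})$ has a sign-changing solution.
\end{thm}

\noindent
This solution comes from a minimization problem in which the Weyl tensor supplies the compactness; see also \cite{CPT}. The argument therefore does not apply to locally conformally flat manifolds. As far as we know, the existence of even one sign-changing solution on a general locally conformally flat manifold has been open. We prove:

\begin{thm}\label{thm:lcf}
Let $(M^n,g)$ be a closed connected locally conformally flat manifold with $R(g)>0$ and $n\geq4$. Then $(\ref{eq:main})$ has a sequence of sign-changing solutions whose energies tend to infinity.
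\end{thm}

\noindent
In particular, for $n\geq4$ Schoen's estimate fails on every manifold to which it applies once positivity is dropped. Combining Theorems \ref{thm:AH} and \ref{thm:lcf} settles the existence problem in high dimensions.

\begin{cor}
Equation $(\ref{eq:main})$ has a sign-changing solution on every closed connected manifold with $R(g)>0$ and $n\geq11$.
\end{cor}

\subsection{Manifolds Which Are Not Simply Connected}

In dimensions $3\leq n\leq10$ the minimization problem of \cite{AH} can fail to have a solution, as Premoselli and V\'etois showed \cite{PV}. Our construction applies for $4\leq n\leq 9$ with no condition on the Weyl tensor. To state the result we need some notation.

\begin{defn}
Let $\cK$ be the set of positive solutions of $(\ref{eq:main})$ of least energy, and let $E_0$ be their energy. Let $E_*$ be the corresponding energy for the round sphere. If $M$ is not simply connected, let $\ell_*$ be the least length of a non-contractible closed curve in any of the metrics $v^{\frac4{n-2}}g$, $v\in\cK$.
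\end{defn}

\begin{thm}\label{thm:main}
Let $(M^n,g)$ be closed, connected and not simply connected, with $R(g)>0$ and $n\geq4$. Assume that $M$ is locally conformally flat or that $n\leq9$. Then there is an integer $N$ such that, for every large multiple $k$ of $N$, equation $(\ref{eq:main})$ has a sign-changing solution $u_k$ with
$$E(u_k)=E_0+kE_*+\left(\frac{(n-2)|S^{n-1}|}{4\,\zeta(n-2)}\,\ell_*^{\,n-2}+o(1)\right)k^{3-n},$$
where $\zeta$ is the Riemann zeta function.

Along a subsequence there are $v\in\cK$ and a non-contractible closed geodesic $\Gamma$ of $v^{\frac4{n-2}}g$, of length $\ell_*$, such that $u_k\to v$ locally uniformly on $M\setminus\Gamma$, and $k^{-1}|u_k|^{\frac{2n}{n-2}}dv_g$ converges to a positive multiple of the arc length measure of $\Gamma$.
\end{thm}

\noindent
For example, when $4\leq n\leq9$ this covers every metric of positive scalar curvature on $\R P^n$ or on $S^1\times S^{n-1}$. We do not treat $n=3$. Among manifolds which are not locally conformally flat, we do not treat those which are simply connected or have $n\geq10$.

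The solution $u_k$ is close to $v$ minus $k$ bubbles of width about $k^{-2}$ strung along $\Gamma$. This shape is due to del Pino, Musso, Pacard and Pistoia \cite{DMPP}, who placed the bubbles at the vertices of a regular polygon on a great circle of $S^n$; compare Wei and Yan \cite{WY}. There symmetry leaves a single parameter to be determined. Here all $(n+1)k$ parameters are free, and both $v$ and $\Gamma$ may be degenerate. The inequality behind Lemma \ref{lemma:straight} appears in the nondegeneracy theorem of Musso and Wei \cite{MW}. Chains with many free parameters have been built for other equations in \cite{AMW,BuM,DWY}.

To handle the degeneracy we fix $N$ of the bubbles at the vertices of a geodesic polygon, as in Morse theory \cite[\S16]{Mi}. We prove that the energy is a uniformly nondegenerate saddle in the remaining bubble parameters. In the vertices, and in the degenerate directions of $v$, it has a stable minimum, so an estimate of its value suffices there. Sections \ref{section:notation} and \ref{section:initial} reduce the problem to finite dimensions. Section \ref{section:energy} compares the reduced energy with an explicit function, which is studied in Section \ref{section:chain}. The theorems are proved in Section \ref{section:proof}.

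\section{Background Solutions, Polygons and Some Notations}
\label{section:notation}

Until the last paragraph of the paper, $(M,g)$ is as in Theorem \ref{thm:main}. We write
$$s=n-2,\qquad p=\frac{n+2}{n-2},\qquad f(u)=|u|^{p-1}u,\qquad F(u)=\frac{|u|^{p+1}}{p+1},$$
and $L_g=-\Delta_g+c(n)R(g)$, so that (\ref{eq:main}) reads $L_gu=f(u)$.

Since $M$ is not conformally diffeomorphic to $S^n$, we have $E_0<E_*$ \cite{Au,S1,SY}. It follows in the usual way \cite{LP} that $\cK$ is nonempty and compact in every $C^m(M)$. Its elements are the positive minimizers of $E$ among all $u\neq0$ with $\int uL_gu=\int|u|^{p+1}$. We first embed $\cK$ in a finite dimensional family.

\begin{lemma}\label{lemma:background}
There are a finite dimensional space $X\subset C^\infty(M)$ with $L^2$-orthogonal projection $\Pi$, an open subset $\cA$ of the unit sphere of $X$, and a smooth family of positive smooth functions $v_a$, $a\in\cA$, with the following properties, where $X_a=X\cap a^\perp$.
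\begin{itemize}
\item[(i)] $\Pi v_a$ is a positive multiple of $a$, and $L_gv_a-f(v_a)\in X_a$.
\item[(ii)] If $\varphi\perp X_a$ and $L_g\varphi-f'(v_a)\varphi\in X_a$, then $\varphi=0$.
\item[(iii)] $E(v_a)\geq E_0$. The set $\cA_0$ where equality holds is compact, and $\{v_a:a\in\cA_0\}=\cK$.
\end{itemize}
\end{lemma}

\pf
Let $X$ be spanned by the eigenfunctions of $L_g$ with eigenvalue at most $T$. As $T\to\infty$, $\Pi v\to v$ in $C^1$, uniformly for $v\in\cK$. Put $a(v)=\Pi v/\|\Pi v\|_{L^2}$.

Suppose that $v,v'\in\cK$, possibly equal, satisfy $a(v)=a(v')=a$. Since $\int vL_gv=\int v'L_gv'$, the difference $v'-v$ is uniformly small when $T$ is large. Let $\cV$ be any function lying between $f'(v)$ and $f'(v')$. For large $T$ the form $\int(\varphi L_g\varphi-\cV\varphi^2)$ is positive definite on $X^\perp$. Its value at $\Pi v$ is close to $(1-p)\int vL_gv<0$. So the form is nondegenerate on $\R a\oplus X^\perp=X_a^\perp$.

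The choice $\cV=f'(v)$ gives (ii) at $v$. The choice $\cV=\int_0^1f'(v+\theta(v'-v))\,d\theta$ gives $v'=v$, so $a(\cdot)$ is injective on $\cK$. By the implicit function theorem, near each $v\in\cK$ the conditions in (i) define a unique smooth family $v_a$. By injectivity and compactness these families fit together on a neighborhood $\cA$ of $a(\cK)$. If $\cA$ is small, then $v_a>0$ and (ii) holds on $\cA$. Finally (i) gives $\int v_aL_gv_a=\int v_a^{p+1}$, which implies (iii).
\stop

Fix a compact neighborhood $\cA_1\subset\cA$ of $\cA_0$, and put $g_a=v_a^{4/(n-2)}g$. Let $N$ be a large integer. A point $P=(P_\nu)_{\nu\in\Z/N}\in M^N$ whose consecutive entries are close determines a closed geodesic polygon of $g_a$. We parametrize it as $c:\R/\Z\to M$, running through each side at constant speed in time $1/N$. Let $\ell_\nu$ be the lengths of its sides, and put
$$\cL(a,P)=N^{s-1}\sum_\nu\ell_\nu^{\,s}\ \geq\ \Big(\sum_\nu\ell_\nu\Big)^s .$$
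Equality holds only when the sides have equal length.

Let $\cS$ be the set of $(a,P)$ such that $a\in\cA_0$, the polygon is non-contractible, and $\cL=\ell_*^s$. It is compact and nonempty. Its polygons are equal subdivisions of shortest non-contractible closed geodesics. The distance between two points of such a geodesic is the length of the shorter arc between them, because a shortcut would produce a shorter non-contractible curve. Hence, for each small $\delta>0$, $\cS$ has a compact neighborhood $\cD\subset\cA_1\times M^N$ on which the polygon is non-contractible, has exterior angles at most $\delta$, and satisfies
\begin{equation}\label{eq:polygon}
|N\ell_\nu-\ell_*|\leq\delta,\qquad \dist_{g_a}(c(\theta),c(\theta'))\geq\tfrac12\ell_*\,|\theta-\theta'|_{\R/\Z}.
\end{equation}

\begin{lemma}\label{lemma:minimum}
Suppose that $\kappa_i\to0^+$, $(a_i,P_i)\in\cD$ and
$$E(v_{a_i})+\kappa_i\cL(a_i,P_i)\leq E_0+\kappa_i(\ell_*^s+o(1)).$$
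Then every limit point of $(a_i,P_i)$ lies in $\cS$, and the left side equals $E_0+\kappa_i(\ell_*^s+o(1))$.
\end{lemma}

\pf
A limit point has $E(v_a)=E_0$, and hence $\cL\geq\ell_*^s$. Since $E(v_{a_i})\geq E_0$, it also has $\cL\leq\ell_*^s$. Both statements follow.
\stop

\section{Initial Steps of the Proof of Theorem \ref{thm:main}}
\label{section:initial}

For $a\in\cA_1$ we use $g_a$ as the background metric, and accordingly replace $u$ by $u/v_a$. This changes neither the equation nor the energy. From now on $L$, $\dist$, integrals and the $L^2$ product $\ip{\cdot}{\cdot}$ refer to $g_a$. Let $\cX=v_a^{-p}X_a$, and let $\pi$ be the orthogonal projection onto $\cX$. Lemma \ref{lemma:background} becomes
\begin{equation}\label{eq:background}
1\perp\cX,\qquad \mu_0:=L1-1\in\cX,\qquad
\big(\varphi\perp\cX,\ L\varphi-p\varphi\in\cX\big)\ \Longrightarrow\ \varphi=0 .
\end{equation}

\subsection{Chains of Bubbles}

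For a large integer $k$ put
$$d=k^{-1},\qquad \varepsilon=d^2,\qquad t=d^s,\qquad \kappa=kt=k^{3-n}.$$
Note that $\kappa\leq d$. Indices lie in $\Z/k$, and $|i-j|$ denotes the cyclic distance.

\begin{defn}
Fix a large constant $C_0$. A {\bf chain} is a family of points $\xi_j\in M$ and numbers $t_j$, $j\in\Z/k$, such that $C_0^{-1}t<t_j<C_0t$ and
$$C_0^{-1}|i-j|d<\dist(\xi_i,\xi_j)<C_0|i-j|d\qquad(i\neq j).$$
\end{defn}

\noindent
The symbols $\lesssim$, $O(\cdot)$ and $o(\cdot)$ refer to $k\to\infty$. They are uniform over all chains and all $a\in\cA_1$.

Put $\sigma_j=\varepsilon+\dist(\cdot,\xi_j)$ and $\sigma=\min_j\sigma_j$. Let $\Omega_j$ be the ball of radius $d/(4C_0)$ about $\xi_j$. These balls are disjoint, and we call their union $\Omega$.

The points $\xi_j$ in a ball of radius $2r$ belong to a string of $O(1+r/d)$ consecutive indices. For $r'\leq r$ they can therefore be covered by $O(r/r')$ balls of radius $r'$. It follows that every ball $D_r$ of radius $r$ satisfies
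\begin{equation}\label{eq:volume}
\Vol(D_r\cap\{\sigma<r'\})\lesssim r\,r'^{\,n-1},\qquad
\int_{D_r}\sigma^{-\lambda}\lesssim r^{n-\lambda}\quad(0\leq\lambda<n-1).
\end{equation}
Fix $\alpha=1/8$, so that $2+\alpha<n-1$. The Green's function of $L$ is $O(\dist^{2-n})$. Split its integral at a point $x$ into the ball of radius $\sigma(x)/2$ and dyadic shells. Then (\ref{eq:volume}) gives
\begin{equation}\label{eq:green}
L^{-1}(\sigma^{-2-\alpha})\lesssim\sigma^{-\alpha}.
\end{equation}

For $\xi\in M$ choose a metric $g_\xi=\Lambda_\xi^{4/(n-2)}g_a$ near $\xi$, depending smoothly on $(a,\xi)$, with $\Lambda_\xi=1+O(\dist(\cdot,\xi)^2)$. Let $r_\xi$ be its distance from $\xi$. If $M$ is locally conformally flat, we take $g_\xi$ to be flat. Otherwise we use conformal normal coordinates \cite[Theorem 5.1]{LP}, so that $R(g_\xi)=O(r_\xi^2)$, and $\det g_\xi=1+O(r_\xi^5)$ in normal coordinates.

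Define $\varepsilon_j$ by $t_j=(n(n-2))^{s/4}\varepsilon_j^{s/2}$. It is comparable to $\varepsilon$. The function $U_j(r)=t_j(\varepsilon_j^2+r^2)^{-s/2}$ satisfies
$$-\Delta U_j=U_j^p\ \text{ on }\R^n,\qquad \int_{\R^n}U_j^p=At_j,\qquad A:=(n-2)|S^{n-1}|.$$
Let $\chi$ be a fixed cut-off function with small support, equal to $1$ near $0$. Put
$$B_j=\Lambda_{\xi_j}\chi(r_{\xi_j})U_j(r_{\xi_j}),\qquad S=\sum_jB_j,\qquad W=1-S,\qquad H_j=1-\sum_{l\neq j}B_l,$$
and $\eta_j=H_j(\xi_j)$. With $r=\dist(\cdot,\xi_j)$ we have
\begin{equation}\label{eq:BU}
B_j=U_j(r)\,(1+O(r^2)).
\end{equation}
For small $r$ this may be differentiated in the point, in $\xi_j$ and in $\log t_j$.

Let $b_j=(d/\sigma_j)^s$. Then $B_j\lesssim b_j$, and on $\Omega_j$ the two are comparable and bounded below. Also $b_j^{p-1}=(d/\sigma_j)^4$, and $b_j^{p-2}\lesssim(d/\sigma_j)^2$ on $\Omega_j$. Summing along the chain and using $s\geq2$, we get
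\begin{equation}\label{eq:sums}
|\nabla^mH_j|\lesssim d^{-m}\ \text{ on }\Omega_j,\qquad
\sum_jb_j\lesssim\frac d\sigma\ \text{ off }\Omega,\qquad
\int_{\Omega_j}\big(b_j^{p-1}+b_j\big)\lesssim td^2\log k .
\end{equation}

Next let $\cR_j=LB_j-f(B_j)$. Away from the cut-off region it is $0$ in the locally conformally flat case, and $O(\sigma_j^2b_j)$ otherwise. In the latter case $n\leq9$. So in both cases, with $\beta=\min\{n-4,5\}$,
\begin{equation}\label{eq:R}
|\cR_j|+|t_j\partial_{t_j}\cR_j|+\sigma_j|\partial_{\xi_j}\cR_j|\lesssim t\sigma_j^{-\beta}.
\end{equation}
Since $\beta\leq s-2$ and $2\beta\leq s+3$, this gives
\begin{equation}\label{eq:R2}
|\cR_j|\lesssim d\,(d/\sigma_j)^4\ \text{ on }\Omega_j,\qquad \sum_{j:\,x\notin\Omega_j}|\cR_j(x)|\lesssim d .
\end{equation}
If $E(B_j)$ is written in normal coordinates of $g_{\xi_j}$, then $\xi_j$ enters only through $R(g_{\xi_j})$ and $\det g_{\xi_j}-1$. The $\xi_j$-derivatives of these functions vanish at the origin to the same orders as the functions do. Hence
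\begin{equation}\label{eq:self}
|E(B_j)-E_*|+|t_j\partial_{t_j}E(B_j)|+|\partial_{\xi_j}E(B_j)|\lesssim t^2\int\sigma_j^{-\beta-s}\lesssim td .
\end{equation}
The assumption that $M$ is locally conformally flat or $n\leq9$ is used only through (\ref{eq:R})--(\ref{eq:self}).

We will use Taylor's formula in the following form. If $B$ is bounded below by a positive constant and $q$ is bounded, then
\begin{equation}\label{eq:taylor}
f(q-B)=-f(B)+f'(B)q+Q(B,q),\qquad |Q|+|\partial_qQ|+|\partial_BQ|\lesssim B^{p-2}.
\end{equation}
From (\ref{eq:sums}) we have
\begin{equation}\label{eq:potential}
\sigma^2f'(W)\lesssim(\varepsilon/\sigma)^2+\sigma^2 .
\end{equation}
Using (\ref{eq:taylor}) on $\Omega$, and the continuity of $f'$ off $\Omega$, we also have
\begin{equation}\label{eq:potential2}
\sup_M\sigma^2|f'(W+\varphi)-f'(W)|=o(1)\quad\text{if $\varphi=O(1)$ on $\Omega$ and $\varphi=o(1)$ off $\Omega$.}
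\end{equation}

\subsection{The Linearized Equation}

Let $U$ be the bubble of width $1$, so that $U_j(x)=\varepsilon_j^{-s/2}U(x/\varepsilon_j)$. Put $Z_0=\frac s2U+y\cdot\nabla U$ and $Z_\iota=\partial_\iota U$ for $1\leq\iota\leq n$. These functions span the finite energy solutions of $-\Delta\varphi=pU^{p-1}\varphi$ on $\R^n$ \cite{BE}.

Put $V_\iota=\chi(|y|)Z_\iota$. In normal coordinates $x$ of $g_a$ at $\xi_j$, define $V_{j\iota}$ by
$$V_{j\iota}\,dv_{g_a}=\varepsilon_j^{-2}V_\iota(x/\varepsilon_j)\,dx,\qquad 0\leq\iota\leq n .$$
Their span does not depend on the frame chosen at $\xi_j$. We use the norms
$$\|\varphi\|_*=\sup_M(\sigma/\varepsilon)^\alpha|\varphi|,\qquad \|h\|_{**}=\sup_M\sigma^2(\sigma/\varepsilon)^\alpha|h| .$$

\begin{lemma}\label{lemma:linear}
Let $k$ be large, $h\in L^\infty(M)$ and $\varphi_0\in\cX$. There are unique $\varphi$, $\mu\in\cX$ and $c_{j\iota}\in\R$ with
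$$L\varphi-f'(W)\varphi=h+\mu+\sum c_{j\iota}V_{j\iota},\qquad \ip{\varphi}{V_{j\iota}}=0,\qquad \pi\varphi=\varphi_0 .$$
They satisfy
$$\|\varphi\|_*+\varepsilon^{-\alpha}|\mu|+\max|c_{j\iota}|\lesssim\|h\|_{**}+\varepsilon^{-\alpha}|\varphi_0| .$$
The same holds with $f'(W)$ replaced by any $\cV$ such that $\sup\sigma^2|\cV-f'(W)|=o(1)$.
\end{lemma}

\pf
The problem is Fredholm of index zero, and the last statement follows by perturbation. So it suffices to prove the estimate. Suppose that along a sequence $k\to\infty$ its left side equals $1$ and its right side tends to $0$. We may assume that $a$ converges and that the sets $\{\xi_j\}$ converge to a Lipschitz curve $\Gamma$.

\noindent{\it Away from the curve.}
We have $\varepsilon^{-\alpha}|\varphi|\leq\sigma^{-\alpha}$. By elliptic estimates and (\ref{eq:volume}), a subsequence of $\varepsilon^{-\alpha}\varphi$ converges to some $\varphi_\infty$, locally uniformly off $\Gamma$ and in $L^1(M)$. We may also assume that $\varepsilon^{-\alpha}\mu\to\mu_\infty$. The function
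$$\varepsilon^{-\alpha}\Big((f'(W)-p)\varphi+h+\sum c_{j\iota}V_{j\iota}\Big)$$
is $O(\sigma^{-2-\alpha})$ and tends to $0$ locally uniformly off $\Gamma$. By (\ref{eq:volume}) it tends to $0$ in $L^1$. Hence $(L-p)\varphi_\infty=\mu_\infty$ on all of $M$, and $\varphi_\infty\perp\cX$. By (\ref{eq:background}), $\varphi_\infty=\mu_\infty=0$.

\noindent{\it Near a center.}
Choose any $j=j(k)$. A subsequence of $\varphi(\varepsilon_jy)$ converges locally uniformly to a function $\tilde\varphi=O((1+|y|)^{-\alpha})$ with
$$-\Delta\tilde\varphi-pU^{p-1}\tilde\varphi=\sum\tilde c_\iota V_\iota,\qquad\int\tilde\varphi V_\iota=0,$$
where $\tilde c_\iota=\lim c_{j\iota}$. Testing with the $Z_\iota$ gives $\tilde c_\iota=0$. Iterating the Green representation then gives $\tilde\varphi=O(|y|^{2-n})$. So $\tilde\varphi$ is a combination of the $Z_\iota$, and by orthogonality $\tilde\varphi=0$.

We have shown that $\varepsilon^{-\alpha}|\mu|+\max|c_{j\iota}|\to0$. We have also shown that, for each fixed $T$, $(\sigma/\varepsilon)^\alpha\varphi\to0$ uniformly on $\{\sigma\geq1/T\}\cup\{\sigma\leq T\varepsilon\}$. On the remaining set $\sigma^2f'(W)\lesssim T^{-2}$ by (\ref{eq:potential}). Thus $\|L\varphi\|_{**}\to0$, and (\ref{eq:green}) gives $\|\varphi\|_*\to0$. This is a contradiction.
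\stop

\subsection{Reduction to Finite Dimensions}

The largest part of the error of $W$ is radial about each $\xi_j$, and we remove it explicitly. Choose $c_*$ so that $pU^{p-1}+c_*V_0$ is orthogonal to $Z_0$. Variation of constants gives a smooth radial solution of
$$-\Delta\Psi-pU^{p-1}\Psi=pU^{p-1}+c_*V_0$$
which is $O(|y|^{-2}\log|y|)$ at infinity. We only use $|\nabla^m\Psi|\lesssim(1+|y|)^{-1-m}$. By adding a multiple of $Z_0$ we arrange that $\int\Psi V_0=0$. Let $\Psi_j$ be $\Psi(x/\varepsilon_j)$ multiplied by a radial cut-off at scale $d$, supported in $\Omega_j$.

\begin{prop}\label{prop:reduction}
For large $k$ and every chain there is a function $u=W+\varphi$ such that
\begin{equation}\label{eq:projected}
Lu-f(u)=\mu+\sum c_{j\iota}V_{j\iota},\qquad\mu\in\cX,\qquad u\perp\cX,\qquad\ip{\varphi}{V_{j\iota}}=0 .
\end{equation}
It depends in a $C^1$ way on $a$ and on the chain. Moreover $\varphi=\sum_j\eta_j\Psi_j+\psi$, and
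\begin{equation}\label{eq:bounds}
|\psi|\lesssim d^{3/4},\qquad|\mu-\mu_0|\lesssim d,\qquad|c_{j0}|\lesssim1,\qquad|c_{j\iota}|\lesssim d^{3/4}\quad(\iota\geq1).
\end{equation}
\end{prop}

\pf
Put $W_1=W+\sum\eta_j\Psi_j$. We claim that
\begin{equation}\label{eq:error}
LW_1-f(W_1)=\mu_0+c_*\sum_j\eta_jV_{j0}+h,\qquad|h|\lesssim d\sigma^{-2}.
\end{equation}
Off $\Omega$ we have $h=1-f(1-S)-\sum f(B_j)-\sum\cR_j$. This is $O(d/\sigma)$ by (\ref{eq:sums}) and (\ref{eq:R2}).

On $\Omega_j$ we apply (\ref{eq:taylor}) with $q=H_j+\eta_j\Psi_j$ and find
$$h=\eta_j\big[L\Psi_j-f'(B_j)(1+\Psi_j)-c_*V_{j0}\big]-f'(B_j)(H_j-\eta_j)-\cR_j+O(1+b_j^{p-2}).$$
In the bracket the cut-off contributes $O(d^{-1})$, and the metric and (\ref{eq:BU}) contribute $O(1)$. The next term is $O(d^3\sigma^{-3})$, and $\cR_j=O(d^5\sigma^{-4})$. Since $d^2\leq\sigma\lesssim d$ on $\Omega_j$, every term is $O(d\sigma^{-2})$. This proves (\ref{eq:error}).

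Because $\varepsilon^{-\alpha}=d^{-1/4}$, we get $\|h\|_{**}\lesssim d^{3/4}$. Also $|\pi W_1|\lesssim\kappa\leq d$. We must solve
$$L\psi-f'(W)\psi=-h+\big[f(W_1+\psi)-f(W_1)-f'(W)\psi\big]+\mu'+\sum c'_{j\iota}V_{j\iota},$$
with $\ip{\psi}{V_{j\iota}}=0$ and $\pi\psi=-\pi W_1$. On a ball $\|\psi\|_*\leq Cd^{3/4}$, the bracket has Lipschitz constant $o(1)$ from $\|\cdot\|_*$ to $\|\cdot\|_{**}$, by (\ref{eq:potential2}). Lemma \ref{lemma:linear} and the contraction principle give a unique solution in this ball, together with the bounds (\ref{eq:bounds}). Since $f$ is $C^1$ and Lemma \ref{lemma:linear} applies to $\cV=f'(u)$, the implicit function theorem gives the $C^1$ dependence.
\stop

We call $\Phi=E(u)$ the {\it reduced energy}. It is a $C^1$ function of $a$ and of the chain.

\begin{lemma}\label{lemma:critical}
For large $k$, at a critical point of $\Phi$ the function $v_au$ is a sign-changing solution of $(\ref{eq:main})$.
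\end{lemma}

\pf
Let $\partial$ be a derivative in $t_j$ or $\xi_j$, with $a$ fixed. Differentiating the constraints in (\ref{eq:projected}) gives
\begin{equation}\label{eq:dPhi}
\partial\Phi=\sum_{l,\iota}c_{l\iota}\ip{V_{l\iota}}{\partial u}=-\sum_{l,\iota}c_{l\iota}\ip{V_{l\iota}}{\partial B_j}-\sum_\iota c_{j\iota}\ip{\partial V_{j\iota}}{\varphi}.
\end{equation}
Let $\partial$ run through $t_j\partial_{t_j}$ and the components of $\varepsilon_j\partial_{\xi_j}$. The matrix $t_j^{-1}\ip{V_{j\iota}}{\partial B_j}$ converges to an invertible one. For $l\neq j$ we have $\ip{V_{l\iota}}{\partial B_j}=O(t^2|l-j|^{-s})$. Also $\ip{\partial V_{j\iota}}{\varphi}=O(t^2)$. By diagonal dominance, all $c_{l\iota}$ vanish at a critical point.

In terms of the metric $g$, the function $\tilde u=v_au$ then satisfies $L_g\tilde u-f(\tilde u)=\tilde\mu\in X_a$. For all values of the parameters we have $\Pi\tilde u=\lambda a$, and $\lambda>0$ because $u\to1$ in $L^1$. The derivative of $\Phi$ in a direction $\dot a\in X_a$ is therefore $\lambda\int\tilde\mu\,\dot a\,dv_g$. Hence $\tilde\mu=0$. Finally, $u$ is negative at each $\xi_j$ and positive far from the chain.
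\stop

\section{Estimates for the Reduced Energy}
\label{section:energy}

Let $m_k$ be the integer part of $k^{9/10}$. We compare $\Phi$ with
$$\cM=\sum_jt_j-\sum_j\sum_{m=1}^{m_k}\frac{t_jt_{j+m}}{\dist(\xi_j,\xi_{j+m})^s}.$$
At the point $\xi_j$,
\begin{equation}\label{eq:H}
H_j=1-\sum_{0<|l-j|\leq m_k}t_l\dist(\cdot,\xi_l)^{-s}+O(d^{3/4}),
\end{equation}
and the gradients of the two sides agree with the same error. Indeed, by (\ref{eq:BU}) a term with $|l-j|=m\leq m_k$ contributes an error $O(dm^{1-s})$. The omitted terms contribute $O(m_k^{1-s})$ to the value and $O(km_k^{-s})$ to the gradient.

\subsection{An Estimate for the Gradient}

\begin{prop}\label{prop:gradient}
Let $\partial$ be $t_j\partial_{t_j}$, or the derivative in $\xi_j$ along a unit vector $e$. Then
$$\partial\Phi=A\,\partial\cM+O(td^{3/4}).$$
\end{prop}

\pf
Put $Z=\partial B_j$. In both cases $|Z|\lesssim b_j/\sigma_j=t\sigma_j^{1-n}$, so $\int_M|Z|\lesssim t$ and $\int_{\Omega_j}|Z|\lesssim td$. In the first case we also have $|Z|\lesssim b_j$.

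We begin with the last sum in (\ref{eq:dPhi}). In the first case it is $O(t^2)$. In the second case $\int|\partial V_{j\iota}|\lesssim t^2/\varepsilon\leq t$, so the terms with $\iota\geq1$ are $O(td^{3/4})$ by (\ref{eq:bounds}). The function $\partial V_{j0}$ is odd about $\xi_j$, up to a relative error $O(\varepsilon)$. On its support $\varphi$ is radial up to $O(d^{3/4})$. So the term with $\iota=0$ is also $O(td^{3/4})$.

The first sum in (\ref{eq:dPhi}), with its sign, equals $-\ip{Lu-f(u)-\mu}{Z}$. We have $LZ=f'(B_j)Z+\partial\cR_j$ and $\ip{\cR_j}{Z}=\partial E(B_j)$. So this sum equals
$$\int JZ+\partial E(B_j)-\ip{\varphi}{\partial\cR_j}+\ip{\mu-\mu_0}{Z},$$
where
$$J=f(u)-1+\sum_lf(B_l)-f'(B_j)\varphi+\sum_{l\neq j}\cR_l .$$
By (\ref{eq:R}), $|\partial\cR_j|\lesssim t\sigma_j^{3-n}$, and $\int_\Omega\sigma_j^{3-n}\lesssim d^2$. Together with (\ref{eq:self}) and (\ref{eq:bounds}), this gives
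$$\partial\Phi=\int JZ+O(td^{3/4}).$$
We divide the integral into three parts.

\noindent{\it Off $\Omega$.}
Here $|J|\lesssim d/\sigma+d^{3/4}$. Applying (\ref{eq:volume}) on dyadic shells about $\xi_j$ gives $\int_{M\setminus\Omega}\sigma^{-1}\sigma_j^{1-n}\lesssim\log k$. So this part is $O(td^{3/4})$.

\noindent{\it On $\Omega_l$ with $l\neq j$.}
Here $|J|\lesssim b_l^{p-1}$ and $|Z|\lesssim d^{-1}|l-j|^{1-n}$. By (\ref{eq:sums}) the sum over $l$ is $O(td\log k)$.

\noindent{\it On $\Omega_j$.}
By (\ref{eq:taylor}), $J=f'(B_j)H_j+Q(B_j,q)+O(1)$ with $q=H_j+\varphi$. The last term contributes $O(td)$.

In the first case $|QZ|\lesssim b_j^{p-1}$, which contributes $O(td^2\log k)$. In the second case write $q=q_0+O(\sigma/d+d^{3/4})$, where $q_0=\eta_j(1+\Psi_j)$ is radial. By (\ref{eq:BU}) and (\ref{eq:taylor}), in normal coordinates,
$$Q(B_j,q)Z\,dv=\Big[-Q(U_j,q_0)\,\partial_eU_j+O\big(d^4\sigma^{-5}(\sigma/d+d^{3/4})+\sigma b_j^p\big)\Big]dx .$$
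The first term is odd, so its integral is zero. We have $\int\sigma b_j^p\lesssim td^2$ and $\int_{\Omega_j}d^3\sigma^{-4}\lesssim td\log k$. Since $n\geq4$, we also have $\int_{\Omega_j}d^4\sigma^{-5}\lesssim t$. So $Q$ contributes $O(td^{3/4})$.

There remains $\int_{\Omega_j}f'(B_j)ZH_j$. In the first case it equals
$$\int_{\Omega_j}t_j\partial_{t_j}(U_j^p)\,\eta_j\,dx+O\Big(\int\frac{\sigma}{d}\,b_j^p\Big)=At_j\eta_j+O(td).$$
In the second case it equals $-\int_{\Omega_j}\partial_e(U_j^p)H_j\,dx+O(td^2)$. We integrate by parts. The boundary term is $O(d^{n-1})=O(td)$. We then expand $\partial_eH_j$ at $\xi_j$. The linear term drops out by symmetry, and the remainder contributes $O(d^{-3}\int_{\Omega_j}\sigma^2b_j^p)=O(td\log k)$. The result is $At_j\,\partial_eH_j(\xi_j)+O(td\log k)$.

In both cases the proposition now follows from (\ref{eq:H}).
\stop

\subsection{An Estimate for the Value}

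\begin{prop}\label{prop:value}
$\Phi=E(v_a)+kE_*+A\cM+o(\kappa)$.
\end{prop}

\pf
Put $\tilde E=E-\ip{\mu_0}{\cdot}$. Since $u$ and $1$ are orthogonal to $\cX$, we have $\tilde E(u)=\Phi$, and $\tilde E(1)$ is the number $E(v_a)$. Let $\cN=LW-f(W)-\mu_0$. Then $|\cN|\lesssim b_j^{p-1}$ on $\Omega_j$, and $|\cN|\lesssim\sum b_j$ off $\Omega$. By (\ref{eq:volume}) and (\ref{eq:sums}), $\int|\cN|\sigma^{-\alpha}\lesssim\kappa$.

We first show that $\int|\varphi|\lesssim\kappa$. With $\cV=\int_0^1f'(W+\theta\varphi)\,d\theta$ we have
\begin{equation}\label{eq:phi}
L\varphi-\cV\varphi=-\cN+(\mu-\mu_0)+\sum c_{j\iota}V_{j\iota},\qquad\pi\varphi=\pi S .
\end{equation}
By (\ref{eq:potential2}), Lemma \ref{lemma:linear} applies to $\cV$. Let $(\varphi',\mu',c')$ be its solution for $h=\sgn\varphi$ and $\varphi_0=0$. Then $|\varphi'|\lesssim\sigma^{-\alpha}$ and $|\mu'|\lesssim1$. Pairing the two equations gives
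$$\int|\varphi|=-\ip{\cN}{\varphi'}-\ip{S}{\mu'}\lesssim\kappa .$$
Next we expand $\tilde E$ at $W$ and use (\ref{eq:phi}) to eliminate $\ip{L\varphi}{\varphi}$. This gives
$$|\tilde E(u)-\tilde E(W)|\lesssim\int\Big(|\cN||\varphi|+\big(1+(d/\sigma)^4\big)\varphi^2+d|\varphi|\Big).$$
The part over $\Omega$ is $o(\kappa)$ by (\ref{eq:sums}). The rest is $O(d^{3/4}\kappa)$, because $|\varphi|\lesssim d^{3/4}$ there.

It remains to compute
$$\tilde E(W)=\tilde E(1)+\sum_jE(B_j)+\frac12\sum_j\int\big(f(B_j)+\cR_j\big)(1-H_j)-\int\Big(F(W)-F(1)+S-\sum_jF(B_j)\Big).$$
Off $\Omega$, the two integrands (the first summed over $j$) are $O(S^2+dS)=O(Sd/\sigma)$. By (\ref{eq:volume}) this has integral $O(d\kappa)$. On $\Omega_j$ they equal $f(B_j)(1-H_j)$ and $-f(B_j)H_j$, up to errors $O(b_j^{p-1}+b_j)$. Therefore
$$\tilde E(W)=E(v_a)+kE_*+A\sum_jt_j\Big(\frac{1-\eta_j}2+\eta_j\Big)+o(\kappa).$$
By (\ref{eq:H}) the sum equals $\cM+o(\kappa)$.
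\stop

\section{Nondegeneracy of the Chain}
\label{section:chain}

Let $k$ be a multiple of $N$, put $k'=k/N$, and let $J_\nu=\{j:\nu k'\leq j<(\nu+1)k'\}$. In this section the implicit constants do not depend on $N$, $\delta$, or the radius $\rho$ introduced below. The symbol $o(1)$ refers to $k\to\infty$ with these three fixed.

\subsection{The Straight Chain}

Consider equal charges $t_j$ at equally spaced points on a line. Change the charges by relative amounts $\tau_j$ and the gaps by relative amounts $e_j$. Up to a constant factor, the second order change of the interaction is
$$\cQ(\tau,e)=\sum_{j\in\Z/k}\ \sum_{m\geq1}\frac1{m^s}\Big[\tau_j\tau_{j+m}-s(\tau_j+\tau_{j+m})\bar e_{j,m}+\frac{s(s+1)}2\,\bar e_{j,m}^{\,2}\Big],$$
where $\bar e_{j,m}=(e_j+\dots+e_{j+m-1})/m$. We use the norm $(\sum\tau_j^2+\sum e_j^2)^{1/2}$.

\begin{lemma}\label{lemma:straight}
There is $\gamma=\gamma(n)>0$ with the following property. For each $N$ and all large $k$, the restriction of $\cQ$ to the subspace $\{\sum_{j\in J_\nu}e_j=0\text{ for all }\nu\}$ has no eigenvalue in $[-\gamma,\gamma]$.
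\end{lemma}

\pf
Put
$$\mathsf a(\theta)=\sum_{m\geq1}\frac{\cos m\theta}{m^s},\qquad
\mathsf b(\theta)=\sum_{m\geq1}\frac{\sin m\theta}{m^{s+1}},\qquad
\mathsf c(\theta)=\sum_{m\geq1}\frac{1-\cos m\theta}{m^{s+2}},$$
and $\omega=2\sin(\theta/2)$. Take the discrete Fourier transform, with frequencies $\theta\in[-\pi,\pi]$, and multiply the transform of $e$ by $\exp(-i\theta/2)$. The symmetric operator $\mathsf T$ of $\cQ$ then becomes multiplication by
$$\mathsf m(\theta)=\begin{pmatrix}\mathsf a&-s\mathsf b/\omega\\-s\mathsf b/\omega&s(s+1)\mathsf c/\omega^2\end{pmatrix},\qquad
\mathsf m(0)=\zeta(s)\begin{pmatrix}1&-s\\-s&s(s+1)/2\end{pmatrix}.$$
This matrix is continuous and even in $\theta$.

We claim that its determinant is negative. At $\theta=0$ this holds because $s>1$. For $0<\theta\leq\pi$ we need $(s+1)\mathsf{ac}<s\mathsf b^2$. The formula
$$\mathsf a(\theta)=\frac1{(s-1)!}\int_0^\infty x^{s-1}\sum_{m\geq1}\exp(-mx)\cos m\theta\ dx$$
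and the monotonicity of the Poisson kernel show that $\mathsf a$ is strictly decreasing on $[0,\pi]$. We have $\mathsf b'=\mathsf a$ and $\mathsf b(0)=\mathsf b(\pi)=0$. Hence $\mathsf b>0$ on $(0,\pi)$ and $\mathsf a(\pi)<0$. This proves the claim where $\mathsf a\leq0$. Where $\mathsf a>0$, we use $\mathsf c'=\mathsf b$ to get
$$\mathsf b(\theta)^2=2\int_0^\theta\mathsf{ab}\ \geq\ 2\mathsf a(\theta)\mathsf c(\theta).$$
The claim follows because $2s>s+1$. Thus $\|\mathsf T^{-1}\|\leq C(n)$.

Now we impose the constraints. Let $w_\nu$ be the unit vector with $\tau=0$ and $e=k'^{-1/2}\mathbf 1_{J_\nu}$. Its Fourier transform concentrates at $\theta=0$ as $k\to\infty$. Hence
$$\ip{\mathsf T^{-1}w_\nu}{w_{\nu'}}\to(\mathsf m(0)^{-1})_{22}\,\delta_{\nu\nu'},\qquad(\mathsf m(0)^{-1})_{22}\neq0 .$$
Suppose that $z$ is orthogonal to all $w_\nu$ and that $\mathsf Tz=h+\sum\lambda_\nu w_\nu$. Apply $\mathsf T^{-1}$ and pair with each $w_\nu$. For large $k$ this gives $(\sum\lambda_\nu^2)^{1/2}\leq C(n)\|h\|$, and then $\|z\|\leq C(n)\|h\|$.
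\stop

\subsection{Chains Along a Polygon}

Let $(a,P)\in\cD$, and let $c$ be its polygon. The points $c(j/k)$ have spacing $d_\nu=\ell_\nu/k'$ on the $\nu$-th side. Put
$$t_\nu^0=\frac{d_\nu^{\,s}}{2\zeta(s)},\qquad t_*=\frac{(\ell_*d)^s}{2\zeta(s)},$$
so that $t_\nu^0=t_*(1+O(\delta))$.

Consider families $z=(\tau_j,y_j)_{j\in\Z/k}$ with $\tau_j\in\R$ and $y_j\in T_{c(j/k)}M$, such that $y_j=0$ at the $N$ vertices. They form a vector bundle over $\cD$. We give it the norm
$$\|z\|^2=\sum_j\tau_j^2+\sum_j|y_{j+1}-y_j|^2,$$
where vectors on the same side are compared by parallel transport. Since $y$ vanishes at the vertices,
\begin{equation}\label{eq:poincare}
\max_j|y_j|\leq\sqrt k\,\|z\|,\qquad d^2\sum_j|y_j|^2\leq N^{-2}\|z\|^2 .
\end{equation}
Along each side we use Fermi coordinates, in which the side lies on the $\mathbf e_1$-axis. For $j\in J_\nu$ let $\xi_j$ be the point with coordinates $d_\nu((j-\nu k')\mathbf e_1+y_j)$, and let $t_j=t_\nu^0(1+\tau_j)$. In this way $\cM$ becomes a function of $(a,P,z)$.

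\begin{prop}\label{prop:saddle}
There is $\gamma_0>0$ such that, if we choose $N$ large, then $\rho>0$ small, and then $\delta$ small, the following holds for all large $k$, all $(a,P)\in\cD$ and all $\|z\|\leq2\rho$.
\begin{itemize}
\item[(i)] The family $(\xi_j,t_j)$ is a chain, with $C_0$ depending only on $(M,g)$.
\item[(ii)] The Hessian $\cH$ of $\cM/t_*$ with respect to $z$, taken at $z=0$, has no eigenvalue in $[-\gamma_0,\gamma_0]$. Moreover
$$\big\|\nabla_z\Phi/(At_*)-\cH z\big\|\leq\tfrac12\gamma_0\rho .$$
\item[(iii)] $\displaystyle\Phi=E(v_a)+kE_*+\frac{A\kappa}{4\zeta(s)}\,\cL(a,P)+o(\kappa)$.
\end{itemize}
\end{prop}

\pf
Consider a pair $(i,j)$ with $j=i+m$ and $1\leq m\leq m_k$. Call it {\it interior} if $i$ and $j$ lie in the same $J_\nu$, and {\it crossing} otherwise. Since $m_k=o(k')$, a crossing pair involves exactly one vertex. At that vertex we identify the frames of the two sides by the smallest rotation which matches their directions. Its angle is at most $\delta$. We compare
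$$I_{ij}=\frac{t_it_j}{t_*\dist(\xi_i,\xi_j)^s}\qquad\text{with}\qquad I^0_{ij}=\frac{(1+\tau_i)(1+\tau_j)}{2\zeta(s)\,|m\mathbf e_1+y_j-y_i|^s}.$$
Note that $|y_j-y_i|\leq2\rho m$. For a variation $z'$ put
$$\mathsf e_{ij}=|\tau_i'|+|\tau_j'|+\frac1m\sum_{i\leq l<j}|y'_{l+1}-y'_l| .$$
For each $m$ we have $\sum_i\mathsf e_{i,i+m}^2\lesssim\|z'\|^2$.

\noindent{\it Interior pairs.}
Let two nearby points have midpoint $\bar x$ and difference $Y$ in Fermi coordinates. Their squared distance is $(g_a)_{\bar x}(Y,Y)$ plus a smooth function which vanishes to fourth order at $Y=0$. The metric differs from the Euclidean one by a smooth tensor which vanishes to second order on the axis. In our case both $Y$ and the distance from $\bar x$ to the axis are $o(1)$.

The squared distance is therefore $|Y|^2$ plus an error with the following two properties. Its derivatives of order $l\leq2$ in $Y$ and of order at most one in $\bar x$ are $o(|Y|^{2-l})$. Its second derivatives in $\bar x$ are $O(|Y|^2)$. Consequently
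\begin{equation}\label{eq:interior}
\big|(D^2I_{ij}-D^2I_{ij}^0)(z',z')\big|\lesssim m^{-s}\Big((\delta+o(1))\,\mathsf e_{ij}^2+d^2\big(|y_i'|^2+|y_j'|^2\big)\Big).
\end{equation}

\noindent{\it Crossing pairs.}
Use normal coordinates at the vertex, dilated by the factor $(m\ell_*d)^{-1}$. After this dilation the metric is $o(1)$-close to the Euclidean metric, and both Fermi charts are $O(\delta)+o(1)$ close to the identity, with any number of derivatives. So $I_{ij}-I^0_{ij}$ has $C^2$ norm $O((\delta+o(1))m^{-s})$ as a function of $(\tau_i,\tau_j,y_i/m,y_j/m)$. Since $y'$ vanishes at the vertex, $|y_i'|+|y_j'|\leq m\,\mathsf e_{ij}$. Thus (\ref{eq:interior}) holds for these pairs too, and in addition
\begin{equation}\label{eq:crossing}
\big|(DI_{ij}-DI^0_{ij})(z')\big|\lesssim(\delta+o(1))\,m^{-s}\,\mathsf e_{ij}.
\end{equation}

These comparisons prove (i) for $|i-j|\leq m_k$. For larger $|i-j|$ it follows from (\ref{eq:polygon}), because $\dist(\xi_j,c(j/k))\lesssim d\sqrt k=o(m_kd)$.

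\noindent{\it The Hessian.}
Let $\cH^0$ be the Hessian of $-\sum I^0_{ij}$ at $z=0$. Split $y_j$ into its tangential part $y_j^1$ and its normal part $y_j^\perp$, and put $e_j=y^1_{j+1}-y^1_j$. Taylor expansion gives
$$\zeta(s)\,\cH^0(z,z)=-\cQ(\tau,e)+\frac s2\sum_j\sum_{m=1}^{m_k}\frac{|y_{j+m}^\perp-y_j^\perp|^2}{m^{s+2}}+o(1)\|z\|^2,$$
where the last term comes from the truncation at $m_k$. The normal part is at least $\frac s2\sum|y_{j+1}^\perp-y_j^\perp|^2$. The vanishing of $y^1$ at the vertices is the constraint in Lemma \ref{lemma:straight}. So $\cH^0$ has no eigenvalue in $[-2\gamma_0,2\gamma_0]$, for some $\gamma_0=\gamma_0(n)>0$.

We sum (\ref{eq:interior}) over all pairs, using (\ref{eq:poincare}) and $\sum m^{-s}<\infty$. We also use $|(D^2I^0_{ij}(z)-D^2I^0_{ij}(0))(z',z')|\lesssim\rho m^{-s}\mathsf e_{ij}^2$. The result is
\begin{equation}\label{eq:hessian}
\big\|D_z^2\cM/t_*-\cH^0\big\|\lesssim N^{-2}+\rho+\delta+o(1)\qquad\text{for }\|z\|\leq2\rho .
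\end{equation}

\noindent{\it The gradient at $z=0$.}
Let $z'$ be supported in one $J_\nu$. We compare with the infinite straight chain which has spacing $d_\nu$, charges $t^0_\nu$, and interactions truncated at $m_k$. In that chain the forces cancel by symmetry. By the choice of $t_\nu^0$, the derivative of its energy in each $\tau_j$ is $O(tm_k^{1-s})$. So its derivative along $z'$ is $O(t\sqrt k\,m_k^{1-s})\|z'\|=o(t)\|z'\|$.

An interior pair has the same first derivative in $\cM$ as in the straight chain, because the side is a geodesic. For each $m$ there are $2m$ relevant crossing pairs. By (\ref{eq:crossing}) their total discrepancy is at most a constant times
$$t(\delta+o(1))\sum_mm^{-s}\sqrt m\,\|z'\|\lesssim t(\delta+o(1))\|z'\| .$$
Summing over $\nu$, we obtain
\begin{equation}\label{eq:center}
\|\nabla_z\cM(0)\|/t_*\lesssim\sqrt N\,\delta+o(1).
\end{equation}

\noindent{\it Conclusion.}
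A variation $z'$ moves $\xi_j$ by $O(d|y_j'|)$ and $\log t_j$ by $O(|\tau_j'|)$. By Proposition \ref{prop:gradient} and (\ref{eq:poincare}),
$$\big|D_z(\Phi-A\cM)(z')\big|\lesssim td^{3/4}\sum_j\big(|\tau_j'|+d|y_j'|\big)\lesssim td^{1/4}\|z'\| .$$
Choose $N$ large, then $\rho$ small, and then $\delta$ much smaller than $\rho/\sqrt N$. Now (ii) follows from this estimate, (\ref{eq:hessian}) and (\ref{eq:center}).

By (\ref{eq:hessian}) and (\ref{eq:center}), $\cM(z)-\cM(0)=O(t)$. At $z=0$ the crossing pairs contribute $O(Nt\log k)=o(\kappa)$. Hence
$$\cM=\sum_\nu k'\Big(t_\nu^0-\zeta(s)\frac{(t_\nu^0)^2}{d_\nu^{\,s}}\Big)+o(\kappa)=\frac{\kappa}{4\zeta(s)}\,\cL(a,P)+o(\kappa).$$
Proposition \ref{prop:value} now gives (iii).
\stop

\section{Proof of Theorems \ref{thm:main} and \ref{thm:lcf}}
\label{section:proof}

Fix $N$, $\rho$ and $\delta$ as in Proposition \ref{prop:saddle}, and let $k$ be a large multiple of $N$. The variables $(a,P,z)$ are local coordinates on the space of all $(a,\xi_j,t_j)$. By Lemma \ref{lemma:critical}, it suffices to find a critical point of $\Phi$ in these variables.

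Split $z=z^++z^-$ according to the positive and negative spectral subspaces of $\cH$. Because of the spectral gap, these subspaces form smooth bundles. Put
$$\cB=\{(a,P,z):(a,P)\in\cD,\ \|z^+\|\leq\rho,\ \|z^-\|\leq\rho\}.$$
By Proposition \ref{prop:saddle}(ii), on $\cB$ we have
\begin{equation}\label{eq:block}
D_z\Phi(z^+)>0\ \text{ if }\|z^+\|=\rho,\qquad D_z\Phi(z^-)<0\ \text{ if }\|z^-\|=\rho .
\end{equation}

Fix a point of $\cS$, and let $\Sigma$ be the disk $\{z^+=0,\ \|z^-\|\leq\rho\}$ over it. By Proposition \ref{prop:saddle}(iii),
\begin{equation}\label{eq:level}
\max_\Sigma\Phi=E_0+kE_*+\frac{A\kappa}{4\zeta(s)}\big(\ell_*^s+o(1)\big).
\end{equation}
Let $\cB'$ be the compact subset of $\cB$ on which $\Phi\leq\max_\Sigma\Phi$. By Proposition \ref{prop:saddle}(iii) and Lemma \ref{lemma:minimum}, the projection of $\cB'$ to $\cD$ approaches $\cS$ as $k\to\infty$. In particular it misses the boundary of $\cD$. By the same two results, every value of $\Phi$ on $\cB'$ has the expansion (\ref{eq:level}).

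Suppose that $\Phi$ has no critical point in $\cB'$. Then there is a smooth vector field near $\cB'$ such that, on $\cB'$:
\begin{itemize}
\item it strictly decreases $\Phi$;
\item it strictly decreases $\|z^+\|$ where $\|z^+\|=\rho$;
\item it strictly increases $\|z^-\|$ where $\|z^-\|=\rho$.
\end{itemize}
Indeed, at a point where one or both norms equal $\rho$, (\ref{eq:block}) shows that $-z^+$, $z^-$ or their sum has these properties. At any other point we take a direction of descent. The conditions are open and convex, so a partition of unity produces the field.

Along this field $\Phi$ decreases at a rate bounded away from zero. Hence every trajectory which starts in $\cB'$ leaves $\cB$ in finite time. It can only leave through $\{\|z^-\|=\rho\}$, and it does so transversally. So the exit time is continuous.

Flow $\Sigma$ up to the exit time and discard the component $z^+$. This deforms a fiber of the disk bundle $\{\|z^-\|\leq\rho\}$ into the sphere bundle, while keeping the boundary of the fiber fixed. That is impossible, since the Thom class with $\Z/2$ coefficients is nonzero on each fiber.

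Therefore $\Phi$ has a critical point in $\cB'$. By Lemma \ref{lemma:critical} it gives a sign-changing solution $u_k=v_au$ of (\ref{eq:main}). Its energy has the expansion (\ref{eq:level}), which is the one stated in the theorem.

Along a subsequence, $(a,P)$ converges to a point of $\cS$. This point determines $v\in\cK$ and the geodesic $\Gamma$. By (\ref{eq:sums}) and (\ref{eq:bounds}), $u_k\to v$ locally uniformly off $\Gamma$. The points $\xi_j$ become equidistributed on $\Gamma$. Moreover $u$ is bounded off $\Omega$, and $\int_{\Omega_j}|u|^{p+1}\to\int_{\R^n}U^{p+1}$ uniformly in $j$. This gives the convergence of the measures, and Theorem \ref{thm:main} is proved.

\medskip

Finally, let $(M,g)$ be as in Theorem \ref{thm:lcf}. If $M$ is not simply connected, Theorem \ref{thm:main} applies. If $M$ is simply connected, it is conformally diffeomorphic to the round sphere by Kuiper's theorem \cite{Ku}, and Theorem \ref{thm:Ding} applies. This proves Theorem \ref{thm:lcf}.

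\end{document}
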